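# The ordered phase of the 4-dimensional $n$-component $|\varphi|^4$ model near its critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the weakly coupled $n$-component $|\varphi|^4$ model on $\mathbb Z^4$, for all $n\ge1$, below the critical temperature and in a magnetic field. We prove that there is long-range order at every temperature below the point where the susceptibility diverges, and that the transition is continuous. The spontaneous magnetisation is asymptotic to a multiple of $t^{1/2}(\log t^{-1})^{3/(n+8)}$. We obtain the equation of state with its logarithmic corrections. We also show that the near-critical scaling limit of the ordered phase is Gaussian, with one massive field and $n-1$ massless Goldstone fields. The proof uses the renormalisation group map of Bauerschmidt, Brydges and Slade only within its known domain. Reflection positivity then removes large fields and reduces infinite-volume questions to integrals on a torus of controlled size.

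## 1 Introduction

In dimension four, the critical exponents of a short-range ferromagnet are expected to take their mean-field values, with logarithmic corrections [LK69, WR73, BGZ73]. For the $n$-component $|\varphi|^4$ model, the order parameter is predicted to vanish like $t^{1/2}(\log t^{-1})^{3/(n+8)}$ at distance $t$ below the critical point. We prove this prediction at weak coupling, for every $n\ge1$. We also determine the equation of state and the scaling limit of the ordered phase.

Rigorous renormalisation group results for this model concern the critical point and the high-temperature phase. For $n=1$, the critical two-point function was analysed in [GK85, FMRS87] and the susceptibility in [HT87]. Bauerschmidt, Brydges and Slade developed a general method, whose perturbative part is [BBS15a]. In [BBS14] they used it to find the logarithmic corrections to the susceptibility and specific heat for all $n$; see also [ST16, Par25]. They noted in [BBS14] that the low-temperature phase lies beyond their method, and singled out continuous symmetry breaking as a major difficulty. Below the critical point the flow leaves the domain where it is controlled. For $n\ge2$, Goldstone modes then prevent a massive expansion from taking over.

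The closest earlier result is due to Lohmann [Loh18], who proved the $(h\log h^{-1})^{1/3}$ law on the critical isotherm for $n=1$. For the Ising model, Aizenman and Fernández [AF86] determined the magnetisation up to powers of a logarithm. Aizenman and Duminil-Copin [ADC21] proved that scaling limits for $n=1$ are Gaussian at and above the critical temperature, at every coupling. See [Pan26] for the near-critical Ising mass. For general $n$, the infrared bound [FSS76] gives long-range order, and Bałaban's method gives spin-wave asymptotics at low temperature [BO99], but neither reaches the critical point. As far as we know, the logarithmic correction to the spontaneous magnetisation has not been established for any $n$. For $n\ge3$, where the usual correlation inequalities are unavailable, the continuity of the transition and the absence of an intermediate phase also appear to be new.

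Section 2 explains the approach. Section 3 contains the definitions and Section 4 the results. Section 5 states the input that we take from the renormalisation group and follows the flow away from the critical point. Section 6 provides the consequences of reflection positivity. The pressure is analysed in Section 7, and local observables in Section 8, where the theorems are proved.

## 2 Mean-field theory at the last scale

This section is motivation, and is not used in the proofs.

Start the flow at distance $t$ from the critical point, in a field $h$. At length $L^j$ the quartic coupling $g_j$ is of order $1/j$. The effective mass term is about $tL^{2j}(g_j/g_0)^{(n+2)/(n+8)}$, and the effective field is $hL^{3j}$. Stop when one of these two reaches $g_j$. The potential per block is then $g_j$ times a Landau polynomial with coefficients of order one. Since $g_j$ is small, mean-field theory should be accurate from this point on. This matching procedure is familiar in physics [NR75], and its last step resembles the Kac limit of [LP66].

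The remaining field is massless, and the renormalisation group estimates compare the effective weight with its Landau approximation only when the field and the volume are not too large. We overcome this with three uses of reflection positivity.

First, Gaussian domination shows that large fields are unlikely under the true measure, so no approximation to the weight is needed there. (The infrared bound was used to justify mean-field theory in a different setting in [BC03].) The zero mode is controlled by the equation of state at the previous scale.

Second, the pressures on two successive tori determine the infinite-volume pressure to within their difference. This is related to transfer-matrix bounds for entropies [CW98, FP11].

Third, local expectations in infinite volume are bounded by a perturbed pressure on a finite torus.

It therefore suffices to work with slightly more than $g_j^{-2}$ blocks. The non-perturbative remainder, of size $g_j^3$ per block, is then negligible.

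## 3 Setup and definitions

Fix $n\ge1$, and let $L$ be a sufficiently large power of $2$. Let $\Lambda=\Lambda_N=(\mathbb Z/L^N\mathbb Z)^4$. For $\phi:\Lambda\to\mathbb R^n$, $g>0$, $\nu\in\mathbb R$ and $h\ge0$, set
$$H(\phi)=\sum_{x\in\Lambda}\Big(\tfrac12\phi_x\cdot(-\Delta\phi)_x+\tfrac14g|\phi_x|^4+\tfrac12\nu|\phi_x|^2-h\phi^1_x\Big).$$
We write $\langle\cdot\rangle_{\nu,h,N}$ for expectation in the probability measure proportional to $e^{-H}d\phi$, and $\bar\phi=|\Lambda|^{-1}\sum_x\phi_x$. The *pressure* and *magnetisation* are
$$p_N=|\Lambda|^{-1}\log\int e^{-H}d\phi,\qquad p=\lim_{N\to\infty}p_N,\qquad M(\nu,h)=\partial_h^+p(\nu,h).$$
Thus $M(\nu,0)$ is the spontaneous magnetisation. Let
$$\gamma=\frac{n+2}{n+8},\qquad \mathsf b=\frac{n+8}{16\pi^2}.$$
For small $g$, let $\nu_c=\nu_c(g)$ be the critical point of [BBS14, Theorem 1.1]. The susceptibility at $\nu_c+t$ is finite for small $t>0$, and diverges like $t^{-1}(\log t^{-1})^\gamma$.

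Our results involve two constants $A,\mathsf z>0$, which depend on $g$ and $n$. Given $t=\nu-\nu_c$ and $h$, let $\lambda=\log\big(1/(|t|+h^{2/3})\big)$. Let $M_*=M_*(t,h)$ be the largest root of
$$h=\frac{t\,M_*}{A\lambda^{\gamma}}+\frac{M_*^3}{\mathsf b\,\mathsf z^2\lambda}.\tag{3.1}$$
A sequence $(t,h)\to(0,0)$ is *ordered* if $M_*>0$ along it and $t\lambda^{1-\gamma}/M_*^2$ is bounded above. Every sequence of nonzero points with $t\le0$ is ordered. The condition excludes only the high-temperature regime where the linear term dominates (3.1). Define masses $m_\perp$ and $m$ by
$$m_\perp^2=\frac{\mathsf zh}{M_*},\qquad m^2=m_\perp^2+\frac{2M_*^2}{\mathsf b\,\mathsf z\,\lambda}.\tag{3.2}$$

For $f\in C_c^\infty(\mathbb R^4,\mathbb R^n)$, with $\Lambda$ identified with a cube centred at the origin, let
$$X(f)=\mathsf z^{-1/2}m^3\sum_{x\in\Lambda}f(mx)\cdot(\phi_x-\bar\phi).\tag{3.3}$$
For a unit vector $e\in\mathbb R^n$ and $\vartheta\ge0$, let
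$$\mathcal Q_e(f)=\int_{\mathbb R^4}\left(\frac{|e\cdot\hat f(k)|^2}{|k|^2+1}+\frac{|\hat f(k)|^2-|e\cdot\hat f(k)|^2}{|k|^2+\vartheta^2}\right)\frac{dk}{(2\pi)^4}.$$
This is the variance for a Gaussian free field with mass $1$ along $e$ and mass $\vartheta$ in the $n-1$ orthogonal directions.

## 4 Main results

Let $n\ge1$ and let $g>0$ be sufficiently small. There are constants $A,\mathsf z>0$, with $A\sim(\mathsf bg)^\gamma$ and $\mathsf z=1+O(g)$ as $g\downarrow0$, for which the following theorems hold.

**Theorem 4.1 (phase transition).**

(i) For every $\nu<\nu_c$, we have $\liminf_N\langle|\bar\phi|^2\rangle_{\nu,0,N}>0$ and $M(\nu,0)>0$. Moreover $M(\nu_c,0)=0$.

(ii) As $t\downarrow0$ and as $h\downarrow0$ respectively,
$$M(\nu_c-t,0)\sim\mathsf z\sqrt{\mathsf b/A}\;t^{1/2}(\log t^{-1})^{3/(n+8)},\qquad M(\nu_c,h)\sim\Big(\frac{(n+8)\mathsf z^2}{24\pi^2}\,h\log h^{-1}\Big)^{1/3}.$$

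**Theorem 4.2 (equation of state).** Along every ordered sequence, $M(\nu_c+t,h)\sim M_*(t,h)$.

**Theorem 4.3 (scaling limit).** Consider an ordered sequence along which $m_\perp/m\to\vartheta$, and either always $h=0$ or always $h>0$. Let $e$ be uniform on the unit sphere in the first case, and the first basis vector $e_1$ in the second. Let $\mathcal N$ be an independent standard normal variable. Then for every $f\in C_c^\infty(\mathbb R^4,\mathbb R^n)$ and every bounded Lipschitz $\Theta:\mathbb R^n\times\mathbb R\to\mathbb R$,
$$\limsup_{N\to\infty}\Big|\big\langle\Theta(\bar\phi/M_*,X(f))\big\rangle_{\nu_c+t,h,N}-E\,\Theta\big(e,\mathcal Q_e(f)^{1/2}\mathcal N\big)\Big|\longrightarrow0 .$$

For $h=0$ we have $\vartheta=0$, so the limit consists of one massive field and $n-1$ massless ones. In this case (3.2) and Theorem 4.2 give
$$\frac{\mathsf z\,m^2}{M^2}\sim\frac{16\pi^2}{(n+8)\log m^{-1}}.$$
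For $n=4$, this is the relation behind the triviality bound on the Higgs mass [LW89].

The restriction to small $g$ comes from [BBS14]. The parameter $m$ is the mass of the scaling limit, and we make no claim about exponential decay rates at fixed $(t,h)$. We expect $A$ to equal the amplitude of the susceptibility, but we neither prove nor use this.

## 5 Flow of coupling constants

Constants $c,C$ may depend on $n$ and $L$ unless we say otherwise. They never depend on $g$, $N$ or the scale $j$.

### 5.1 The renormalisation group map

We use the massless decomposition of [BBS15a, Section 6.1],
$$(-\Delta_{\mathbb Z^4})^{-1}=\int_0^\infty\mathcal C_s\,\frac{ds}s=\sum_{j\ge1}C_j .$$
The kernel $\mathcal C_s$ is positive semi-definite, independent of $L$, has range $s$, and obeys $|\nabla^\alpha\mathcal C_s|\le c_\alpha s^{-2-|\alpha|}$. The partial sum $w_j=C_1+\dots+C_j$ is the integral over $s\le\frac12L^j$, and $w_0=0$. Also $|C_j|\le CL^{-2j}$.

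Let $\beta_j=(n+8)\sum_x(w_{j+1;0,x}^2-w_{j;0,x}^2)$. By Parseval's identity $\beta_j\ge0$, and $\beta_j\to\mathsf b\log L^2$ by [BBS15a, Lemma 6.3]. Given a small $g_0>0$, define $\bar g_0=g_0$ and $\bar g_{j+1}=\bar g_j-\beta_j\bar g_j^2$. This sequence is nonincreasing, and
$$\bar g_j\sim\frac1{\mathsf b\log L^{2j}},\qquad\sum_{i\ge j}\bar g_i^2|\log\bar g_i|\le C\bar g_j|\log\bar g_j|.\tag{5.1}$$

At scale $j$, a triple $V=(g,z,\mu)$ denotes the function
$$V(Y,\varphi)=\sum_{x\in Y}\Big(\tfrac14g|\varphi_x|^4+\tfrac12L^{-2j}\mu|\varphi_x|^2+\tfrac12z\,\varphi_x\cdot(-\Delta\varphi)_x\Big).$$
Given $V_0$, let $Z_j(\varphi)=E\,e^{-V_0(\Lambda,\varphi+\xi)}$, where $\xi$ is Gaussian with covariance $w_j$. Pave $\Lambda$ by blocks $B$ of side $L^j$. A *polymer* $Y$ is a union of blocks, and $|Y|$ is the number of its blocks. For a fixed integer $p_\Phi\ge4$, let
$$\|\varphi\|=\max_{x\in\Lambda}\max_{|\alpha|\le p_\Phi}L^{j(1+|\alpha|)}|\nabla^\alpha\varphi_x| .$$

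The following theorem collects the results we need from [BBS14, Sections 2–4], with the mass parameter equal to zero. They rest on [BBS15a, BS15a, BS15b] and [BBS15b, Sections 6–7]. Here $K$ is a function of a polymer and of the field, with norm $\|K\|_j$.

**Theorem 5.1 (Bauerschmidt, Brydges, Slade).** Let $L$ be large and $g_0$ small. For $j+1<N$ there is an analytic map $(V,K)\mapsto(V_+,K_+)$ on the convex set
$$\mathbb D_j=\big\{C_{\mathcal D}^{-1}\bar g_j<g<C_{\mathcal D}\bar g_j,\ \ |z|,|\mu|<C_{\mathcal D}\bar g_j,\ \ \|K\|_j<\alpha_0\bar g_j^3\big\},$$
with the following properties.

(i) Suppose the orbit started from $V_0$ and the trivial $K_0$ lies in $\mathbb D_i$ for $i\le j$. Then
$$Z_j=e^{-u_j|\Lambda|}\sum_YK_j(Y)\prod_{B\not\subset Y}e^{-V_j(B)}\big(1+W_j(B)\big),\tag{5.2}$$
where the constant $u_j$ and the triple $V_j$ do not depend on $N$. The function $K_j$ factorises over connected components, and $K_j(\varnothing)=1$. For connected $Y$,
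$$|K_j(Y,\varphi)|\le C\bar g_j^{\,3+a(|Y|-16)_+}\,e^{|Y|\,\|\varphi\|^2/\ell_0^2}.\tag{5.3}$$
Here $a\in(0,\frac1{16}]$ is independent of $L$, and $\ell_0\to\infty$ as $L\to\infty$. For $y\ge1$, on the ball $\|\varphi\|\le y$, the polynomial $W_j(B)$ and its Lipschitz constant are at most $C\bar g_j^2y^6$.

(ii) There is a quadratic change of variables $\check V=T_j(V)=V+O(|V|^2)$, with $T_0$ the identity, in which
$$\check g_+=\check g-\beta_j\check g^2+\mathsf e^g,\qquad\check z_+=\check z-\theta_j\check g^2+\mathsf e^z,$$
$$\check\mu_+=L^2(1-\gamma\beta_j\check g)\check\mu+\eta_j\check g-\xi_j\check g^2-\pi_j\check g\check z+\mathsf e^\mu .$$
The coefficients are bounded, and $\eta_j=(n+2)L^{2(j+1)}C_{j+1;0,0}$. On $\mathbb D_j$ we have $\|K_+\|_{j+1}<\alpha_0\bar g_{j+1}^3$ and
$$|\mathsf e|\le C\bar g_j^3,\qquad\|D_V\mathsf e\|+\|D_VK_+\|\le C\bar g_j^2,\qquad\|D_K\mathsf e\|\le C,\qquad\|D_KK_+\|\le\tfrac12 .$$

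(iii) There are $z_0^c,\nu_0^c=O(g_0)$ such that the orbit started from $(g_0,z_0^c,\nu_0^c)$ lies in $\mathbb D_j$ for all $j$. It satisfies $\check g^c_j=\bar g_j+O(\bar g_j^2|\log\bar g_j|)$ and $\check z_j^c,\check\mu_j^c=O(\bar g_j)$. With $\mathsf z=1+z_0^c$, every small $g$ equals $g_0/\mathsf z^2$ for some $g_0$, and then $\nu_c(g)=\nu_0^c/\mathsf z$.

The bound (5.3) is the definition of the norm of $K$ in [BS15b], with the local field norm in the regulator bounded by the global one. The constant $\ell_0$ is chosen in [BS15a] so that, in particular, $C_{1;0,0}\le\ell_0^2L^{-2}$. This forces $\ell_0\to\infty$. The constant $C_{\mathcal D}$ may be taken as large as desired, and we take it so that $|z_j^c|,|\mu_j^c|\le(C_{\mathcal D}-3)\bar g_j$.

From now on we replace $\phi$ by $\mathsf z^{1/2}\phi$. We write $t,h,M,M_*$ for $\mathsf zt$, $\mathsf z^{1/2}h$, $\mathsf z^{-1/2}M$, $\mathsf z^{-1/2}M_*$, and keep $\lambda$ unchanged. This removes $\mathsf z$ from (3.1)–(3.3). The Hamiltonian becomes
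$$\tfrac12(\phi,-\Delta\phi)+V_0(\Lambda,\phi)-h\sum_x\phi_x^1,\qquad V_0=(g_0,z_0^c,\nu_0^c+t),$$
and we regard the pressure as a function of $(t,h)$.

### 5.2 Flow away from the critical point

Let $\sigma_j=tL^{2j}(\bar g_j/g_0)^\gamma$. We call $t$ *admissible at scale $j$* if $|\sigma_j|\le\bar g_j$. It is then admissible at all earlier scales. Let $G_j=L^{2j}\sum_{i>j}C_{i;0,0}$, which is bounded.

**Lemma 5.2.** If $t$ is admissible at scale $j$, the orbit lies in $\mathbb D_i$ for $i\le j$. Define $\hat t=(\check\mu_j-\check\mu_j^c)/\bar g_j$. Then
$$\hat t=\kappa_j(t)\,\sigma_j/\bar g_j,\qquad\tfrac12\le\kappa_j(t)\le2 .$$
As $t\to0$ and $j\to\infty$, $\kappa_j(t)$ converges to a limit $\kappa_\infty$, and $\kappa_\infty\to1$ as $g_0\to0$. Moreover,
$$g_j=\bar g_j+O(\bar g_j^2|\log\bar g_j|),\qquad\mu_j+(n+2)g_jG_j=\bar g_j\hat t+O(\bar g_j^2).\tag{5.4}$$

*Proof.* Let $\tilde g_i,\tilde z_i,\tilde\mu_i,\tilde K_i$ be the differences between the given orbit and the critical one, in the transformed variables. We prove by induction that
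$$\|\tilde K_i\|_i\le C_2\bar g_i^2|\tilde\mu_i|,\qquad|\tilde g_i|+|\tilde z_i|\le C_3\bar g_i^2|\tilde\mu_i|.\tag{5.5}$$
The left-hand sides vanish for $i=0$. Assume (5.5), and that the orbit is in $\mathbb D_i$. For small $g_0$, Theorem 5.1(ii) and the mean value theorem give
$$\tilde\mu_{i+1}=L^2\big(1-\gamma\beta_i\check g_i^c+O(\bar g_i^2)\big)\tilde\mu_i,\tag{5.6}$$
$$\|\tilde K_{i+1}\|_{i+1}\le(\tfrac12C_2+C)\bar g_i^2|\tilde\mu_i|,\qquad|\tilde g_{i+1}|+|\tilde z_{i+1}|\le(2C_3+CC_2+C)\bar g_i^2|\tilde\mu_i| .$$
By (5.6), $\bar g_{i+1}^2|\tilde\mu_{i+1}|\ge4\bar g_i^2|\tilde\mu_i|$. So (5.5) advances if $C_2$ and then $C_3$ are chosen large.

The factor multiplying $L^2\tilde\mu_i$ in (5.6) equals $(\bar g_{i+1}/\bar g_i)^\gamma(1+O(\bar g_i^2|\log\bar g_i|))$. By (5.1), $\tilde\mu_{i+1}=\kappa_{i+1}(t)\sigma_{i+1}$ with $\kappa_{i+1}(t)=1+O(g_0|\log g_0|)$. For $i+1\le j$ this gives $|\tilde\mu_{i+1}|\le2\bar g_{i+1}$, so the orbit is in $\mathbb D_{i+1}$. Each factor in the product defining $\kappa_j(t)$ converges as $t\to0$, by analyticity. The tail of the product is uniformly close to $1$, by (5.1). Hence $\kappa_\infty$ exists.

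Finally, let $\Sigma_i=\mu_i^c+(n+2)g_i^cG_i$. Theorem 5.1(ii) gives $\Sigma_{i+1}=L^2\Sigma_i+O(\bar g_i^2)$. Since $\Sigma_i$ is bounded, backward summation gives $\Sigma_j=O(\bar g_j^2)$. With (5.5), this proves (5.4). ∎

We define $A=(\mathsf bg_0)^\gamma/\kappa_\infty$.

## 6 Reflection positivity

The statements in this section hold for all $t$ and $h$. Gaussian domination [FSS76] states that
$$\langle e^{(f,\phi)}\rangle_N\le e^{(f,(-\Delta)^{-1}f)/(2\mathsf z)}\qquad\text{if }\textstyle\sum_xf_x=0 .\tag{6.1}$$
We write $\|Y\|_{\rm sg}=\inf\{y>0:Ee^{|Y|^2/y^2}\le2\}$ for the sub-Gaussian norm.

On a four-dimensional discrete cube or torus, the Sobolev–Poincaré inequality $\|u-\bar u\|_4\le C\|\nabla u\|_2$ holds with a universal constant. By duality and (6.1), the average $\bar\phi_\Box$ over a cube $\Box$ of side $\ell$ obeys
$$\|\bar\phi_\Box-\bar\phi\|_{\rm sg}\le C/\ell .\tag{6.2}$$

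**Lemma 6.1.** Let $d_N=p_N-p$. Then $0\le d_{N+1}\le\frac4Ld_N$. In particular, for $L\ge16$,
$$d_N\le2(p_N-p_{N+1}),\qquad d_{N+i}\le L^{-i/2}d_N .\tag{6.3}$$

*Proof.* Let $P(a_1,\dots,a_4)$ be the pressure on a rectangular torus whose sides are powers of $L$. It is bounded below, as we see by restricting to $|\phi_x|\le1$.

The partition function is $\operatorname{Tr}T^{a_1}$, with $T=e^{-U/2}\mathcal Be^{-U/2}$. Here $U$ is the energy within a hyperplane, and $\mathcal B\ge0$ is the Gaussian convolution operator given by the bonds between two hyperplanes. So $T\ge0$, and $P=(a_2a_3a_4)^{-1}\log\|T\|_{a_1}$ in terms of Schatten norms. Hence $P$ is nonincreasing in each variable, and extends by monotone limits to infinite arguments.

Since $\|T\|_{La_1}\le\|T\|_{a_1}^{1/L}\|T\|_\infty^{1-1/L}$, we have
$$P(La_1,\cdot)\le L^{-1}P(a_1,\cdot)+(1-L^{-1})P(\infty,\cdot).$$
Apply this in each variable. It bounds $p_{N+1}$ by a convex combination of values of $P$ with arguments in $\{L^N,\infty\}$. The value $p$ has weight $(1-L^{-1})^4\ge1-4/L$, and all the others are at most $p_N$. ∎

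Pave $\Lambda_N$ by $J$ cubic *cells* of side $\ell$, where $\ell$ is a power of $L$ with $1<\ell<L^N$. For a function $F$ of the spins in one cell, let $F_\Box$ be its image in the cell $\Box$ under reflections in the planes between cells. Let $\langle\cdot\rangle^F_N$ be the measure tilted by $\exp\sum_\Box F_\Box$.

**Lemma 6.2.** Let $|F|\le1$. For all $N'\ge N$,
$$\langle F\rangle_{N'}\le J^{-1}\log\big\langle e^{\sum_\Box F_\Box}\big\rangle_N+\ell^4d_N .\tag{6.4}$$
For any function $T$ of the spins in one cell,
$$\langle e^T\rangle_N^F\le e^2\big\langle e^{\sum_\Box T_\Box}\big\rangle_N^{1/J}.\tag{6.5}$$

*Proof.* Let $p_N^F$ be the pressure of the tilted model. On a rectangular torus, let $T_0$ be the transfer kernel across one slab of cells, and put $T_1=\mathcal B^{1/2}T_0\mathcal B^{1/2}$. The next slab is the mirror image of the first. So the partition function is $\operatorname{Tr}(T_1T_1^*)^{a_1/2\ell}$. Monotonicity of Schatten norms, in each direction, gives $p^F_{N'}\le p_N^F$. By Jensen's inequality and reflection symmetry,
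$$\langle F\rangle_{N'}\le\ell^4(p_{N'}^F-p_{N'})\le\ell^4(p_N^F-p),$$
which is (6.4).

The tilted measure is reflection positive in the planes between cells. The chessboard estimate [FILS78] gives $\langle e^T\rangle^F_N\le(\langle e^{\sum T_\Box}\rangle^F_N)^{1/J}$. The density of the tilt is at most $e^{2J}$, and (6.5) follows. ∎

## 7 Analysis of the pressure

### 7.1 The field at scale $j$

Fix $j$, an admissible $t$, and $h$ with $\hat h:=L^{3j}h/\bar g_j\le1$. Write $\varepsilon=\bar g_j\le g_0$ and $\delta=10^{-3}$. Unless stated otherwise, the torus is chosen so that $R=L^{N-j}$ satisfies
$$\varepsilon^{-1/2}\le R\le\varepsilon^{-1/2-\delta}.\tag{7.1}$$
Set
$$\tau=(\log\varepsilon^{-1})^{1/2},\qquad r=\varepsilon R^2\tau^2,\qquad\text{so that}\quad\tau^2\le r\le\varepsilon^{-3\delta}.$$

We now measure lengths in units of $L^j$ and fields in units of $L^{-j}$. Blocks become unit cubes, the torus has side $R$, and gradients are difference quotients. Inner products and $L^p$ norms refer to $\int=L^{-4j}\sum_x$. The inequalities (6.1), (6.2) and the Sobolev–Poincaré inequality are unchanged.

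Let $\omega(k)\asymp|k|^2$ be the Fourier multiplier of $-\Delta$, let $w(k)$ be that of $w_j$, and let $\Gamma=1/\omega-w$. Then
$$0\le w(k)\le C,\qquad0\le\Gamma(k)\le c_q|k|^{-2}(1+|k|)^{-q}\quad\text{for every }q,\tag{7.2}$$
with $c_q$ independent of $L$. Indeed, in lattice units, the range and derivative bounds on $\mathcal C_s$ give $\hat{\mathcal C}_s(k)\le c_qs^2(1+s|k|)^{-q}$ for $s\ge1$, and we integrate over $s\ge\frac12L^j$. For $j=0$ the claim is immediate. The operator $S=\omega\Gamma=1-\omega w$ has range at most $2$.

Let $P_\Gamma$ be the law of a Gaussian field $\zeta$ with no zero mode and with covariance $\Gamma$ on the other modes. Let $\xi$ have the Gaussian law $P_w$ with covariance $w$. For $\Phi\in\mathbb R^n$ put $\phi=\Phi+\zeta+\xi$. Define a probability measure $\mathbb P$ by normalising
$$e^{-V_0(\Lambda,\phi)+\varepsilon\hat hR^4\Phi^1}\,d\Phi\,P_\Gamma(d\zeta)\,P_w(d\xi).$$
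Completing the square in each Fourier mode gives the following facts.

- The field $\phi$ has the law $\langle\cdot\rangle_N$.
- The field $\zeta-S(\phi-\bar\phi)$ is independent of $\phi$. It is centred Gaussian with covariance $wS\le\Gamma$ on the nonzero modes.
- The vector $\Phi-\bar\phi$ is independent of $\phi$. It is Gaussian with mean $\varepsilon\hat hw(0)e_1$ and variance $w(0)R^{-4}$ in each component.

The pair $(\Phi,\zeta)$ has weight $e^{\varepsilon\hat hR^4\Phi^1}Z_j(\Phi+\zeta)$ with respect to $d\Phi\,P_\Gamma(d\zeta)$. The total mass is
$$\Xi(\hat h)=\int e^{\varepsilon\hat hR^4\Phi^1}E_\Gamma Z_j(\Phi+\zeta)\,d\Phi .$$

In lattice units, the product of the nonzero eigenvalues of $-\Delta$ is $L^{2N}e^{{\rm const}\cdot|\Lambda|+O(1)}$ [CJK10]. So the Gaussian normalisation, together with the Jacobian $|\Lambda|^{n/2}L^{-jn}$ of the zero mode, is $R^ne^{p_G|\Lambda|+O(1)}$ for a constant $p_G$. Therefore, for every $\hat h$,
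$$\log\Xi(\hat h)=R^4\Big(L^{4j}\big(p_N(t,h)-p_G\big)+\tfrac12w(0)\varepsilon^2\hat h^2\Big)+O(\log R),\tag{7.3}$$
where the error term does not depend on $t$ or $h$.

Since $S^2/\omega+wS=\Gamma$ and $\mathsf z\ge\frac12$, (6.1) gives
$$\mathbb E\,e^{(f,\zeta)}\le e^{(f,\Gamma f)}\qquad\text{if }\textstyle\int f=0 .\tag{7.4}$$

### 7.2 Small fields

Write $\zeta=\sum_{s\ge0}\zeta_s$, where $\zeta_0$ contains the modes with $|k|>1$, and $\zeta_s$ those with $2^{-s}<|k|\le2^{1-s}$. There are $O(r)$ nonempty shells, and they are independent under $P_\Gamma$. Let $s_*$ be the least integer with $2^{-s_*}\le\varepsilon^{1/4}$. Put $\zeta^{\rm hi}=\sum_{s<s_*}\zeta_s$ and $\zeta^{\rm lo}=\zeta-\zeta^{\rm hi}$. For a constant $\Omega\ge1$, define
$$\mathcal G=\{\|\zeta^{\rm hi}\|\le\Omega\tau\}\cap\bigcap_s\{\|\zeta_s\|\le r2^{-s}\}.$$
This is the intersection of an event $\mathcal G^{\rm hi}$ for $\zeta^{\rm hi}$ and an event $\mathcal G^{\rm lo}$ for $\zeta^{\rm lo}$. On $\mathcal G$ we have $\|\zeta^{\rm lo}\|\le2r\varepsilon^{1/4}\le1$.

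**Lemma 7.1.** Let $\Omega$ be large, independently of $L$. Under any law of $\zeta$ obeying (7.4), the conditions $\|\zeta_s\|\le r2^{-s}$ all hold with probability at least $1-e^{-cr^2}$, and $\mathcal G$ has probability at least $9/10$.

*Proof.* On a unit block, $\sup|u|^2\le C\sum_{\beta\in\{0,1\}^4}\int|\nabla^\beta u|^2$, by iteration of the one-dimensional inequality. Suppose that $\|\nabla^\alpha u_x\|_{\rm sg}\le y_0$ for all $x$ and all $|\alpha|\le p_\Phi+4$. Jensen's inequality and a union bound over blocks then give
$$\Pr(\|u\|>yy_0)\le2R^4e^{-cy^2},\tag{7.5}$$
with $c$ independent of $L$. By (7.2) and (7.4), we can take $y_0=C2^{-s}$ for $u=\zeta_s$. This gives the first claim, since $r\ge\log\varepsilon^{-1}$ and $R^4\le\varepsilon^{-3}$. For $u=\zeta$ we can take $y_0$ to be a constant independent of $L$. So for large $\Omega$, we have $\|\zeta\|\le(\Omega-1)\tau$ with probability at least $1-\varepsilon$. ∎

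We fix $\Omega$ large enough for this lemma and for Lemma 8.2. We then fix $L$ so large that $9\Omega^2\le\frac12a\ell_0^2$, and finally take $g_0$ small. If $|\Phi|\le\tau$ and $\mathcal G$ holds, then $\Phi+\zeta$ and $\Phi+\zeta^{\rm hi}$ both lie in the ball of the next lemma.

**Lemma 7.2.** On the ball $\|\varphi\|\le3\Omega\tau$,
$$Z_j(\varphi)=\exp\big(-u_j|\Lambda|-V_j(\Lambda,\varphi)+\mathcal W(\varphi)+O(1)\big),$$
where $\mathcal W=\sum_B\log(1+W_j(B))$ and its Lipschitz constant are at most $r^5$.

*Proof.* The bound on $\mathcal W$ holds because $C\varepsilon^2R^4\tau^6\le r^5$. On the ball, each factor $e^{-V_j(B)}(1+W_j(B))$ lies in $[\frac12,2]$, and $e^{\|\varphi\|^2/\ell_0^2}\le\varepsilon^{-a/2}$. Divide the sum in (5.2) by its term with $Y=\varnothing$. The result differs from $1$ by at most $e^y-1$, where
$$y=\sum_{Y\text{ connected}}2^{|Y|}|K_j(Y)|\le R^4\sum_{i\ge1}C^i\varepsilon^{3+a(i-16)_+-ai/2}\le CR^4\varepsilon^{5/2}.$$
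We used that at most $C^i$ connected polymers with $i$ blocks contain a given block. By (7.1), $y\le C\varepsilon^{1/2-4\delta}$ is small. ∎

### 7.3 Integration of the nonzero modes

Wick ordering and sub-Gaussian norms in this subsection refer to $P_\Gamma$.

**Lemma 7.3.** Let $2\le i\le4$ and $s_1\le\dots\le s_i$. For any choice of components, the monomial $\mathcal M=\int{:}\zeta_{s_1}\cdots\zeta_{s_i}{:}$ satisfies
$$\|\mathcal M1_{\mathcal G}\|_{\rm sg}\le CR^2r^3\,2^{s_1-s_2-\dots-s_i}.$$
For $\mathcal M=\int{:}\zeta_s\cdot(-\Delta\zeta_s){:}$, the same norm is at most $CR^2r\,4^{-s}$.

*Proof.* Condition on all shells other than $s_1$, and assume that they obey their bounds $\|\zeta_s\|\le r2^{-s}$. Then $\mathcal M$ is a centred polynomial in $\zeta_{s_1}$. Write $\zeta_{s_1}$ as the image of a standard Gaussian vector under an operator of norm at most $C2^{s_1}$.

The $L^2$ gradient of $\mathcal M$ in $\zeta_{s_1}$ is, pointwise, a sum of Wick monomials with one factor $\zeta_{s_1}$ removed. So the gradient in the standard Gaussian vector has norm at most
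$$\varsigma=CR^2r^32^{s_1-s_2-\dots-s_i}$$
on the convex set $\{\|\zeta_{s_1}\|\le r2^{-s_1}\}$. The same bound holds in mean square without this restriction. By the Gaussian Poincaré inequality, $|\mathcal M|\le2\varsigma$ with probability at least $3/4$.

Extend $\mathcal M$ from the convex set, which has probability at least $9/10$, to a $\varsigma$-Lipschitz function. The median of the extension lies in $[-2\varsigma,2\varsigma]$. Gaussian concentration gives
$$P_\Gamma\big(\mathcal G\cap\{|\mathcal M|>(2+y)\varsigma\}\big)\le2e^{-y^2/2},$$
which proves the first claim. The second is proved in the same way. It uses $\|\Delta\zeta_s\|_2\le C4^{-s}\|\zeta_s\|_2$ for $s\ge1$, and $\|\Delta\zeta_0\|_2\le CR^2\|\zeta_0\|$. ∎

Let $|\Phi|\le\tau$. The variance of a component of $\zeta_x$ is $G_{j,R}=R^{-4}\sum_{k\ne0}\Gamma(k)$, and
$$G_{j,R}=G_j+O(R^{-2}).$$
To see this, note that for each $C_i$ with $j<i\le N$, the Riemann sum including $k=0$ is exact, by the finite range. The omitted zero modes contribute $O(R^{-2})$ in total. The terms with $i>N$ contribute $O(R^{-2})$ to each side. Similarly, $R^{-4}\sum_{k\ne0}S(k)$ equals a constant independent of $R$, minus $R^{-4}$.

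Up to a term independent of $\Phi$, the quantity $R^{-4}E_\Gamma V_j(\Lambda,\Phi+\zeta)$ equals
$$U_R(\Phi)=\tfrac14g_j|\Phi|^4+\tfrac12\big(\mu_j+(n+2)g_jG_{j,R}\big)|\Phi|^2 .$$
By (5.4) and the two estimates just made,
$$E_\Gamma V_j(\Lambda,\Phi+\zeta)=R^4\Big(a'_j(t)+\varepsilon\big(\tfrac14|\Phi|^4+\tfrac12\hat t|\Phi|^2\big)\Big)+O(r^3),$$
with $a_j'(t)$ independent of $R$ and $\Phi$. Since $\int\zeta=0$, we also have
$$V_j-E_\Gamma V_j=\sum_{i=2}^4\frac1{i!}\int D^iU_R(\Phi)\,{:}\zeta^{\otimes i}{:}\;+\;\tfrac12z_j\int{:}\zeta\cdot(-\Delta\zeta){:}\,.\tag{7.6}$$

Expand (7.6) in shells. This gives $O(r^4)$ monomials, with coefficients $O(\varepsilon r)$. By Lemma 7.3, any partial sum of these terms, multiplied by $1_{\mathcal G}$, has sub-Gaussian norm at most $C\varepsilon R^2r^8\le Cr^9$. Such a bound controls exponential moments on $\mathcal G$ from above, and Jensen's inequality controls them from below. With Lemma 7.2, we obtain
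$$E_\Gamma[Z_j(\Phi+\zeta);\mathcal G]=\exp\Big(R^4\big(a_j''(t)-\varepsilon(\tfrac14|\Phi|^4+\tfrac12\hat t|\Phi|^2)\big)+O(r^{18})\Big).\tag{7.7}$$
Here $a_j''(t)=-a_j'(t)-L^{4j}u_j$ is independent of $N$.

### 7.4 The Landau formula

Let $\Psi(\hat t,\hat h)=\max_{u\ge0}(\hat hu-\frac12\hat tu^2-\frac14u^4)$. The maximiser $v=v(\hat t,\hat h)$ is the largest root of $v^3+\hat tv=\hat h$. It is continuous on $\mathbb R\times[0,\infty)$, and satisfies $v=\partial_{\hat h}^+\Psi$ and $\hat t+v^2\ge0$. Direct expansion gives
$$\Psi-\big(\hat hu-\tfrac12\hat tu^2-\tfrac14u^4\big)=\tfrac14(u^2-v^2)^2+\tfrac12(\hat t+v^2)(u-v)^2 .\tag{7.8}$$
Let $\mathcal S=\{\Phi:\big||\Phi|^2-v^2\big|\le\varepsilon^{1/4}\}$, and let $N_j$ be the least $N$ with $L^{N-j}\ge\bar g_j^{-1/2}$. The sequence $N_j$ is nondecreasing.

**Proposition 7.4.** There is $a_j(t)$, independent of $N$ and $h$, such that for all $N_j\le N\le\infty$,
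$$L^{4j}p_N(t,h)=a_j(t)+\varepsilon\Psi(\hat t,\hat h)+O(\varepsilon^2\tau^{36}).\tag{7.9}$$
If (7.1) holds, then
$$\mathbb P\big(\mathcal G\cap\{\Phi\notin\mathcal S\}\big)\le e^{-\varepsilon^{-1/3}}.\tag{7.10}$$

*Proof.* We use induction on $j$. The hypothesis is that, for all $t$ admissible at scale $j$ and all $N\ge N_j$,
$$L^{4j}\big(p_N(t,2\bar g_jL^{-3j})-p_N(t,0)\big)\le C_1\bar g_j .\tag{7.11}$$

*The case $j=0$.* Write $\phi=\bar\phi+\phi'$, and integrate $\phi'$ against the Gaussian law with covariance $(-\mathsf z\Delta)^{-1}$. For $h=2g_0$, the single-site potential is at least $g_0(|\phi_x|^2-C)$. So the remaining weight is at most $e^{g_0|\Lambda|(C-|\bar\phi|^2)}$, and its integral is at most $e^{Cg_0|\Lambda|}$. For $h=0$, restrict to $|\bar\phi|\le1$ and use Jensen's inequality to get the lower bound $e^{-Cg_0|\Lambda|}$. This proves (7.11) for $j=0$, if $C_1$ is large. We also take $C_1\ge6L^4$.

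*The zero mode.* Assume (7.11) at scale $j$, and let (7.1) hold. The function $\Xi$ is even and convex. By $O(n)$ invariance of $Z_j$ and (7.3), each component of $\Phi$ obeys
$$\mathbb E\,e^{\pm\varepsilon R^4\Phi^i}\le\Xi(2)/\Xi(0)\le e^{(C_1+1)\varepsilon R^4}.$$
Since $\varepsilon R^4\ge\varepsilon^{-1}$ and $\tau$ is large, it follows that $\mathbb P(|\Phi|>\tau)\le e^{-1/\varepsilon}$.

*The torus.* By (7.4) and Lemma 7.1, the event $\mathcal G\cap\{|\Phi|\le\tau\}$ carries at least half of the total mass $\Xi(\hat h)$. On this event we use (7.7). We bound the integral over $\Phi$ from above by its maximum times the volume. We bound it from below by restricting to a ball of radius $R^{-4}$ around $ve_1$. This gives
$$\log\Xi(\hat h)=R^4\big(a_j''(t)+\varepsilon\Psi(\hat t,\hat h)\big)+O(r^{18}).\tag{7.12}$$
By (7.8), the part with $\Phi\notin\mathcal S$ is smaller by a factor $\exp(-\frac14\varepsilon^{3/2}R^4+O(r^{18}))$. Since $\varepsilon^{3/2}R^4\ge\varepsilon^{-1/2}$, this proves (7.10).

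*Larger volumes.* For $N=N_j$ and $N=N_j+1$ we have $r=O(\tau^2)$. So (7.3) and (7.12) give (7.9) for these two tori. By (6.3),
$$L^{4j}d_{N_j}\le C\varepsilon^2\tau^{36}.\tag{7.13}$$
Since $p\le p_N\le p_{N_j}$, (7.9) holds for all $N\ge N_j$. Its constants do not depend on $C_1$.

*Advancing the induction.* We have $\Psi(\hat t,1)-\Psi(\hat t,0)\le v(\hat t,1)\le2$, because $|\hat t|\le2$. Also $2\bar g_{j+1}L^{-3}\le\bar g_j$, and $p_N$ is increasing in $h$. So (7.9) bounds the left-hand side of (7.11) at scale $j+1$ by $3L^4\bar g_j\le C_1\bar g_{j+1}$. ∎

## 8 Analysis of local observables

We keep the setting of Section 7, and assume that $v\ge c_0$ for a constant $c_0>0$. Constants, and the required smallness of $\varepsilon$, may now depend on $c_0$. We take $R$ to be the largest power of $L$ allowed by (7.1). By (6.3) and (7.13),
$$L^{4j}d_N\le C\varepsilon^{2+\delta/2}\tau^{36}\le\varepsilon^{2+\delta/3}.\tag{8.1}$$

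### 8.1 The low modes

For a unit vector $e$, define the nonnegative matrix
$$\mathsf M_e=\varepsilon\big((\hat t+v^2)\mathbb 1+2v^2ee^T\big).$$
Let $P_e$ be the centred Gaussian law of $\zeta^{\rm lo}$ with covariance $(\Gamma^{-1}+\mathsf M_e)^{-1}$.

**Lemma 8.1.** Let $\Phi\in\mathcal S$ and $e=\Phi/|\Phi|$. For any function $\mathcal F$ of $\zeta^{\rm lo}$ with $|\log\mathcal F|\le r^2$,
$$E_\Gamma[Z_j(\Phi+\zeta)\mathcal F;\mathcal G]\le C\,E_\Gamma[Z_j(\Phi+\zeta);\mathcal G]\;E_e\mathcal F .$$

*Proof.* We have $D^2U_R(\Phi)=\mathsf M_e+O(\varepsilon^{5/4})$. Write (7.6) as $\mathcal H+Q+Y$. Here $\mathcal H$ is the sum of the monomials involving only $\zeta^{\rm hi}$, and $Q=\frac12\int{:}\zeta^{\rm lo}\cdot\mathsf M_e\zeta^{\rm lo}{:}$.

Quadratic monomials involving two different shells vanish. So $Y$ consists of three kinds of terms:

- cubic and quartic monomials with at least one low factor;
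- quadratic low monomials with coefficients $O(\varepsilon^{5/4})$;
- the low part of the $z_j$ term.

Each gains a factor $\varepsilon^{1/4}$, either from its coefficient or from Lemma 7.3. Hence
$$\|Y1_{\mathcal G}\|_{\rm sg}\le C\varepsilon^{1/4}r^9\le\varepsilon^{1/5},\qquad P_\Gamma(\mathcal G\cap\{|Y|>1\})\le2e^{-\varepsilon^{-2/5}}.$$

Define
$$\mathcal D_0=e^{-\mathcal H-Q+\mathcal W(\Phi+\zeta^{\rm hi})},\qquad\mathcal D_1=Z_j(\Phi+\zeta)\,e^{u_j|\Lambda|+E_\Gamma V_j}.$$
On $\mathcal G$ we have $r^5\|\zeta^{\rm lo}\|\le1$, so Lemma 7.2 gives $\mathcal D_1=\mathcal D_0e^{-Y+O(1)}$. As in the proof of (7.7), for $i=0,1$,
$$E_\Gamma[\mathcal D_i^2;\mathcal G]\le e^{Cr^{18}},\qquad E_\Gamma[\mathcal D_i;\mathcal G]\ge e^{-Cr^{18}}.$$
Now $r^{18}\ll\varepsilon^{-2/5}$. By the Cauchy–Schwarz inequality, the event $\{|Y|>1\}$ therefore contributes at most half of $E_\Gamma[\mathcal D_i\mathcal F;\mathcal G]$. It follows that $E_\Gamma[\mathcal D_1\mathcal F;\mathcal G]$ and $E_\Gamma[\mathcal D_0\mathcal F;\mathcal G]$ agree up to constant factors. The same holds with $\mathcal F=1$.

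The function $\mathcal D_01_{\mathcal G}$ is a product of a function of $\zeta^{\rm hi}$ and $e^{-Q}1_{\mathcal G^{\rm lo}}$. Therefore
$$\frac{E_\Gamma[\mathcal D_0\mathcal F;\mathcal G]}{E_\Gamma[\mathcal D_0;\mathcal G]}=\frac{E_e[\mathcal F;\mathcal G^{\rm lo}]}{P_e(\mathcal G^{\rm lo})}.$$
The covariance of $P_e$ is at most $\Gamma$, so the denominator is at least $9/10$ by Lemma 7.1. ∎

### 8.2 Passage to infinite volume

Fix $\rho\ge1$. Let the cells have side $\ell$, the least power of $L$ with $\ell\ge\rho\varepsilon^{-1/2}$. Their number $J$ satisfies
$$c_\rho\varepsilon^{-4\delta}\le J\le\varepsilon^2R^4=r^2/\tau^4 .$$
For a function $F$ of the spins in one cell, with $|F|\le1$, let $\mathbb P^F$ be $\mathbb P$ tilted by $\exp\sum_\Box F_\Box(\phi)$. Its density is at most $e^{2J}$. So
$$\mathbb P(\mathcal E)\le e^{-cr^2}\quad\text{implies}\quad\mathbb P^F(\mathcal E)\le e^{-cr^2/2}.\tag{8.2}$$
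This does not cover the bound on $\zeta^{\rm hi}$ in $\mathcal G$, which needs a separate argument.

**Lemma 8.2.** If $\Omega$ is large, independently of $L$, then $\mathbb P^F(\mathcal G)\ge9/10$.

*Proof.* The conditions on the shells follow from Lemma 7.1 and (8.2). By (7.5), it remains to bound the sub-Gaussian norm of each component of $\nabla^\alpha\zeta_x$ under $\mathbb P^F$, by a constant independent of $L$.

The field $\zeta-S(\phi-\bar\phi)$ is unaffected by the tilt and has covariance at most $\Gamma$. So it suffices to treat $(f,\phi-\bar\phi)$, where $f$ is a derivative of the kernel of $S$. This function has bounded support and, by (7.2), bounded $L^2$ norm. Hence $\|f\|_1+\|f\|_{4/3}\le C$, and $f$ meets at most $16$ cells. Decompose
$$(f,\phi-\bar\phi)=\sum_\Box(f1_\Box,\phi-\bar\phi_\Box)+\sum_\Box\Big(\int_\Box f\Big)\cdot(\bar\phi_\Box-\bar\phi).$$

Let $T$ be a term of the first sum. The sum of its reflected copies is $(\tilde f,\phi)$, where $\tilde f$ has mean zero on each cell. The Sobolev–Poincaré inequality on each cell gives $|(\tilde f,u)|\le CJ^{1/2}\|\nabla u\|_2$. Thus $(\tilde f,(-\Delta)^{-1}\tilde f)\le CJ$. By (6.5) and (6.1), $\mathbb E^Fe^{yT}\le e^{2+Cy^2}$ for all real $y$.

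Let $T$ be a term of the second sum. By Jensen's inequality and (6.2),
$$\mathbb E^Fe^{yT}\le\big(e^{2J}\,\mathbb E\,e^{yJT}\big)^{1/J}\le e^{3+Cy^2J\ell^{-2}},$$
and $J\ell^{-2}\le1$. All these constants are independent of $L$. ∎

**Proposition 8.3.** Let $\Theta:\mathbb R^n\times\mathbb R\to[-1,1]$ be Lipschitz. Let $f$ be supported in a cell $\Box_0$, with $\int f=0$ and $\|f\|_2\le C\varepsilon^{1/2}$. Then for all $N'\ge N$,
$$\big\langle\Theta\big(\bar\phi_{\Box_0}/v,(f,\phi)\big)\big\rangle_{N'}\le\sup_{|e|=1}E_e\Theta\big(e,(f,\zeta^{\rm lo})\big)+C'\varepsilon^{\delta/6}.$$
The constant $C'$ depends on $\rho$, $c_0$, $C$ and the Lipschitz constant of $\Theta$.

*Proof.* Let $\theta=\varepsilon^{\delta/6}$ and $F=\theta\,\Theta(\bar\phi_{\Box_0}/v,(f,\phi))$. Let $f_\Box$ be the reflected copies of $f$. Let $\mathcal E$ be the event that $\mathcal G$ holds, that $\Phi\in\mathcal S$, and that for every cell
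$$|\bar\phi_\Box-\Phi|\le\varepsilon^{1/8},\qquad|(f_\Box,\phi-\zeta^{\rm lo})|\le\varepsilon^{1/8}.\tag{8.3}$$

Under $\mathbb P$, the first quantity in (8.3) has sub-Gaussian norm $O(\varepsilon^{1/2})$, by (6.2) and the law of $\Phi-\bar\phi$. For the second, let $\Pi$ be the projection onto the low modes. Then
$$(f_\Box,\phi-\zeta^{\rm lo})=\big((1-S\Pi)f_\Box,\phi\big)-\big(\Pi f_\Box,\zeta-S(\phi-\bar\phi)\big).$$
By (7.2), $(1-S\Pi)^2/\omega\le C\varepsilon^{-1/2}$ and $wS\le C$. So (6.1) gives sub-Gaussian norm $O(\varepsilon^{1/4})$. Hence (8.3) fails with $\mathbb P$-probability at most $e^{-r^2}$. Together with (7.10), (8.2) and Lemma 8.2, this gives $\mathbb P^F(\mathcal E)\ge\frac12$.

Define $\mathcal F_e=\exp\big(\theta\sum_\Box\Theta(e,(f_\Box,\zeta^{\rm lo}))\big)$, so that $|\log\mathcal F_e|\le J\le r^2$. On $\mathcal E$, the sum $\sum_\Box F_\Box$ differs from $\log\mathcal F_{\Phi/|\Phi|}$ by $O(J\varepsilon^{1/8})$. Lemma 8.1, integrated over $\Phi\in\mathcal S$, gives
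$$\big\langle e^{\sum F_\Box}\big\rangle_N\le2\,\mathbb E\big[e^{\sum F_\Box};\mathcal E\big]\le C'e^{C'J\varepsilon^{1/8}}\sup_eE_e\mathcal F_e .$$

By the Poincaré inequality on each cell, $\sum_\Box(f_\Box,u)^2\le C'\|\nabla u\|_2^2$. The covariance of $P_e$ is at most $(-\Delta)^{-1}$. So $\log\mathcal F_e$ has Lipschitz constant at most $C'\theta J^{1/2}$ in the Cameron–Martin norm of $P_e$. Gaussian concentration and the reflection invariance of $P_e$ give
$$\log E_e\mathcal F_e\le\theta J\,E_e\Theta\big(e,(f,\zeta^{\rm lo})\big)+C'\theta^2J .$$
Insert these bounds into (6.4), whose last term is $\ell^4L^{4j}d_N$ in the present units, and divide by $\theta$. By (8.1), the total error is
$$C'\theta+C'\theta^{-1}\big(\varepsilon^{1/8}+J^{-1}+\varepsilon^{\delta/3}\big)\le C'\varepsilon^{\delta/6}.\qquad∎$$

### 8.3 Proof of Theorems 4.1–4.3

Let $(t,h)\ne(0,0)$, with $|t|\le g_0$ and $h\le\frac12g_0$. Let $j$ be the largest scale at which $t$ is admissible and $\hat h\le\frac12$. By maximality and Lemma 5.2,
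$$|\hat t|\le2,\qquad|\hat t|+\hat h\ge c .\tag{8.4}$$

**Bounds on the magnetisation.** Suppose that $v\ge c_0$. Apply Proposition 8.3 with $\rho=1$, $f=0$ and $\Theta(u,\cdot)=\min\{1,||u|-1|\}$. Use (6.2) to replace $\bar\phi_{\Box_0}$ by $\bar\phi$. For all large $N'$, we obtain
$$\big\langle\min\{1,\big||\bar\phi|/v-1\big|\}\big\rangle_{N'}\le C\varepsilon^{\delta/6}.\tag{8.5}$$

Given $|\bar\phi|$, the direction $e$ of $\bar\phi$ has density proportional to $\exp(\varepsilon\hat hL^{4(N'-j)}|\bar\phi|\,e\cdot e_1)$ on the sphere. So for each $\eta>0$, the probability that $\bar\phi^1\ge(1-\eta)(1-2C\varepsilon^{\delta/6})v$ is bounded below uniformly in $N'$. Since $e^{|\Lambda|(p_{N'}(t,h+h')-p_{N'}(t,h))}$ is the expectation of $e^{h'\sum_x\phi_x^1}$ in lattice units, it follows that
$$L^jM\ge(1-2C\varepsilon^{\delta/6})\,v .\tag{8.6}$$
In the other direction, we use the convexity of $p$ in $h$, and (7.9) at $\hat h$ and $\hat h+\varepsilon^{1/2}$. This gives
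$$L^jM\le v(\hat t,\hat h+\varepsilon^{1/2})+C\varepsilon^{1/2}\tau^{36}.\tag{8.7}$$

*Proof of Theorem 4.2.* As $(t,h)\to0$, we have $j\to\infty$. Moreover $L^{-2j}$ equals $|t|+h^{2/3}$ up to factors polynomial in $j$, so $\log L^{2j}\sim\lambda$. By (5.1), Lemma 5.2 and the definition of $A$,
$$\varepsilon\sim\frac1{\mathsf b\lambda},\qquad\hat t=(1+o(1))\frac{tL^{2j}}{\varepsilon A\lambda^\gamma}.$$
Thus (3.1) says that $v_*=L^jM_*$ is the largest root of
$$\hat h=(1+o(1))\,\hat t\,v_*+(1+o(1))\,v_*^3 .$$
By continuity of the largest root, $v_*=v+o(1)$.

Along an ordered sequence we have $\hat t\le Cv_*^2$, while always $\hat t\ge-v^2$. If $v\to0$ along a subsequence, then $\hat t\to0$ and $\hat h\to0$, contrary to (8.4). So $v\ge c_0$ eventually. Now (8.6) and (8.7) give $L^jM=v+o(1)\sim L^jM_*$. ∎

*Proof of Theorem 4.1.* Part (ii) is Theorem 4.2 with $h=0$ or with $t=0$. It implies $M(\nu_c,0)\le\lim_{h\downarrow0}M(\nu_c,h)=0$.

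Let $h=0$ and $-g_0\le t<0$. Then $v=|\hat t|^{1/2}\ge c_0$ by (8.4), with $c_0$ depending only on $L$. Since $\varepsilon\le g_0$ is small, (8.5) gives long-range order and (8.6) gives $M>0$.

For $t<-g_0$ we use the classical argument, in lattice units. Let $\partial_i$ be the derivative under a constant shift of the $i$th component of the field. Integration by parts gives $\langle\partial_i^2H\rangle=\langle(\partial_iH)^2\rangle\ge0$. Summing over $i$, we get
$$n(\nu_0^c+t)+(n+2)g_0\langle|\phi_0|^2\rangle\ge0 .$$
By (5.4) at scale $0$ on the critical orbit, $\nu_0^c=-(n+2)g_0G_0+O(g_0^2)$. Hence $\langle|\phi_0|^2\rangle\ge nG_0+\frac n{n+2}-O(g_0)$. On the other hand, (6.1) gives $\limsup_N\langle|\phi_0-\bar\phi|^2\rangle\le nG_0/\mathsf z=nG_0+O(g_0)$. So $\liminf_N\langle|\bar\phi|^2\rangle>0$. If $M$ were zero, the exponential Chebyshev inequality would give $\langle|\bar\phi|^2\rangle\to0$. So $M>0$. ∎

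*Proof of Theorem 4.3.* We return to the units of scale $j$, and may assume $f\ne0$. Let $\hat m=L^jm$. By (3.2) and the proof of Theorem 4.2,
$$L^{2j}m_\perp^2=\varepsilon(\hat t+v^2+o(1)),\qquad\hat m^2=\varepsilon(\hat t+3v^2+o(1))\asymp\varepsilon .$$
So $\mathsf M_e/\hat m^2\to ee^T+\vartheta^2(\mathbb 1-ee^T)$. Put $f_m=\hat m^3f(\hat m\,\cdot)$. Then $X(f)=(f_m,\phi-\bar\phi)$ and $\|f_m\|_2=O(\varepsilon^{1/2})$.

After the substitution $k=\hat mq$, the variance of $(f_m,\zeta^{\rm lo})$ under $P_e$ is a Riemann sum in $q$. Its mesh $2\pi/(R\hat m)$ tends to zero, and its cutoff $2^{1-s_*}/\hat m$ tends to infinity. On the low modes, $|k|^2\Gamma(k)\to1$ uniformly, by (7.2). The summand is dominated by $C|q|^{-2}(1+|q|)^{-4}$. So the variance converges to $\mathcal Q_e(f)$, uniformly in $e$.

Take $\rho$ so large that, after a translation, $f_m$ is supported in a cell $\Box_0$. Let $f'$ be $f_m$ minus its mean on $\Box_0$, extended by zero outside $\Box_0$. Then
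$$X(f)-(f',\phi)=\Big(\int f_m\Big)\cdot(\bar\phi_{\Box_0}-\bar\phi).$$
By (6.2), this has $L^2$ norm at most $C/(\hat m\ell)\le C/\rho$. The same bound holds for $(f_m-f',\zeta^{\rm lo})$ under $P_e$.

The function $e\mapsto E\,\Theta(e,\mathcal Q_e(f)^{1/2}\mathcal N)$ is Lipschitz on the unit sphere, since $\mathcal Q_e(f)$ is smooth in $e$ and bounded below. Extend it to a bounded Lipschitz function $\bar\Theta$ on $\mathbb R^n$. Apply Proposition 8.3, with the test function $f'$, to suitable multiples of $\pm(\Theta-\bar\Theta)$. Using (6.2) again and $v_*/v\to1$, we obtain
$$\limsup_{N'\to\infty}\Big|\big\langle\Theta(\bar\phi/v_*,X(f))\big\rangle_{N'}-\big\langle\bar\Theta(\bar\phi/v_*)\big\rangle_{N'}\Big|\le o(1)+C/\rho .$$
Here $C$ is independent of $\rho$, and $\rho$ is arbitrary.

By (8.5), $|\bar\phi|/v_*\to1$ in probability. The direction of $\bar\phi$ has the conditional density given after (8.5). It is uniform when $h=0$, and concentrates at $e_1$ as $N'\to\infty$ when $h>0$. In lattice units, $\bar\phi/v_*$ is $\bar\phi/M_*$. This completes the proof. ∎
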